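# Permanental dominance holds for all but finitely many immanants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb's permanental dominance conjecture predicts that the permanent of a positive semidefinite matrix is at least each of its normalized immanants. This was known through order 15. We prove it for all sufficiently large orders and for all orders up to 43. In every order we prove it for all partitions with at most six parts greater than two. The proofs use no machine computation.

## 1. Introduction

Let $\lambda\vdash n$ have character $\chi^\lambda$, degree $f^\lambda$ and $\ell(\lambda)$ rows. Put
$$\bar d_\lambda(A)=\frac1{f^\lambda}\sum_{\sigma\in S_n}\chi^\lambda(\sigma)\prod_i a_{i,\sigma(i)} .$$
Call $\lambda$ *dominated* if $\bar d_\lambda(A)\le\operatorname{per}A$ for every complex Hermitian positive semidefinite (PSD) matrix $A$ of order $n$. Lieb's conjecture [8], restricted to ordinary immanants, says that every partition is dominated. See [11] for a survey.

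**Previous results.** James and Liebeck [4] treated two-row partitions, and Heyfron [3] treated hooks. Pate [9, 10] treated, among other families, partitions with at most three parts greater than two, and those with four such parts whose second and third parts are equal. This gave all $n\le13$.

The best previous range is $n\le15$, due to Li [7], who used exact computer certificates. Li also treated $(m,4,3,3)$, the shapes $(a,b,3,3)$ with $b\ge4$ and $5a\ge8b$, and shapes with a very long first row. Li showed that these families and Pate's class, even when closed under Pate's node-moving operation, contain a vanishing proportion of all partitions.

**New results.**

**Theorem A.** *There is an $n_0$ such that every partition of every $n\ge n_0$ is dominated.*

**Theorem B.** *Let $\lambda\vdash n$ have exactly $h$ parts greater than $2$. Then $\lambda$ is dominated in each of the following cases:*

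1. $n\le43$;
2. $h\le6$;
3. $\lambda_1\ge5(h-1)$.

One step in the proof of Theorem A is of independent interest. Let $s(\sigma)$ be the number of points moved by $\sigma$.

**Theorem C.** *If a class function $\phi$ on $S_n$ satisfies $|\phi(\sigma)|\le10^{-5s(\sigma)}$ for all $\sigma$, then every PSD matrix $A$ satisfies*
$$\Big|\sum_\sigma\phi(\sigma)\prod_ia_{i,\sigma(i)}\Big|\le\operatorname{per}A.$$

We do not compute $n_0$. Finitely many partitions, all with $44\le n<n_0$, remain undecided. We make no claim about Lieb's conjecture for general subgroups.

**Quoted results.** We use standard representation theory of $S_n$ and $GL_d$, Wick's formula, and monotonicity of the permanent in the PSD order. We also use the following three results, where $A_S$ denotes a principal submatrix.

* **(L)** [8] If $A$ is PSD, then $\operatorname{per}A\ge\operatorname{per}A_S\operatorname{per}A_{S^c}$. In particular $\operatorname{per}A\ge\prod_i a_{ii}$.
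* **(FS)** [2] There is an absolute constant $a_0\ge1$ such that
$$|\chi^\lambda(\sigma)|/f^\lambda\le\big(a_0\max\{\lambda_1,\ell(\lambda),|\sigma|\}/n\big)^{|\sigma|},$$
where $|\sigma|$ is the least number of transpositions with product $\sigma$.
* **(LS)** [6] Uniformly over $\nu\vdash s$ and fixed-point-free $\sigma\in S_s$, one has $|\chi^\nu(\sigma)|\le(f^\nu)^{1/2+o(1)}$ as $s\to\infty$.

**Conventions.** Falling and rising factorials are written $z^{\underline j}$ and $z^{\overline j}$. The cell in row $a$ and column $t$ has content $\operatorname{ct}=t-a$. Inner products are antilinear in the first argument. The norms $\|\cdot\|$ and $\|\cdot\|_F$ of a matrix are its operator and Frobenius norms. By diagonal scaling, it suffices to prove the theorems for *correlation matrices*, that is, PSD matrices with unit diagonal.

## 2. Rows as creation operators

Write $a_{ij}=\langle x_i,x_j\rangle$, with the $x_i$ in a Hilbert space $V$ of finite dimension at least $n$. Put $x=x_1\otimes\dots\otimes x_n$.

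**Lemma 1.** *Let $g$ be a PSD operator on $V^{\otimes n}$ commuting with $GL(V)$, and let $\pi\in S_n$ be uniformly random. Then*
$$\mathbb E\langle\pi x,g\pi x\rangle=\sum_\nu p_\nu\bar d_\nu(A),$$
*where the $p_\nu\ge0$ do not depend on $A$, and $p_\nu=0$ if $g$ kills the $\nu$-isotypic component. The sum of the $p_\nu$ is the value of the left side at orthonormal $x_i$.*

*Proof.* By Schur–Weyl duality, $\mathbb E\,\pi^{-1}g\pi$ is a nonnegative combination of the isotypic projections $P_\nu$. Moreover $\|P_\nu x\|^2=(f^\nu)^2\bar d_\nu(A)/n!$ and $\bar d_\nu(I)=1$. ∎

Fix $m\ge n$ and let $\mathcal F=\Lambda(V\otimes\mathbb C^m)$. We call the standard basis vectors of $\mathbb C^m$ *colours*. Let $\psi_c^*(y)$ be exterior multiplication by $y\in V$ in colour $c$, and let $\psi_c(y)$ be its adjoint. For an orthonormal basis $(e_a)$ of $V$, put $\psi_{ca}=\psi_c(e_a)$. For a symmetric tensor $v\in V^{\otimes k}$ define
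$$R(v)=\sum_{a_1,\dots,a_k}v_{a_1\dots a_k}\,\psi^*_{1a_1}\cdots\psi^*_{ka_k}.$$
These operators commute with one another up to sign.

Let $\rho_j$ be the partial trace of $vv^*$ over $k-j$ factors. For $u\in\mathcal F$ and a set $C=\{c_1,\dots,c_j\}$ of $j\le k$ colours, put
$$b_C=\sum_{a,a'}(\rho_j)_{a,a'}\langle\psi_{c_ja_j}\cdots\psi_{c_1a_1}u,\ \psi_{c_ja'_j}\cdots\psi_{c_1a'_1}u\rangle .$$
Since $\rho_j$ is PSD, $b_C\ge0$. Define
$$B_j=\sum_{|C|=j}b_C,\qquad F_{u,v}(z)=\sum_{j=0}^k\frac{k^{\underline j}}{z^{\overline j}}B_j .$$
The anticommutation relations give
$$R(v)^*R(v)=\sum_{a,a'}v_a\bar v_{a'}\prod_{c\le k}(\delta_{a_ca'_c}-\psi^*_{ca_c}\psi_{ca'_c}).$$
Hence
$$\|R(v)u\|^2=\sum_{C\subseteq[k]}(-1)^{|C|}b_C. \tag{1}$$

Suppose $u$ has degree $p$, and view it isometrically as an antisymmetric tensor in $V^{\otimes p}\otimes(\mathbb C^m)^{\otimes p}$. Then
$$B_j=\sum_{I\subseteq[p],\,|I|=j}\langle u,(\rho_j)_Iu\rangle=\sum_{I\subseteq[p],\,|I|=j}\langle u\otimes v,\tau_I(u\otimes v)\rangle. \tag{2}$$
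Here $(\rho_j)_I$ acts on the $V$-factors in the positions $I$, and $\tau_I$ exchanges those factors with $j$ factors of $v$. The first equality is the usual expression of a $j$-particle operator through creation and annihilation operators. Terms with a repeated colour vanish because $v$ is symmetric. The nonnegativity of (2) is the partial-swap positivity used by Pate and Li.

For a $k$-set $S\subseteq[n]$ let $v_S=k!^{-1/2}\sum x_{s_1}\otimes\dots\otimes x_{s_k}$, summed over the orderings of $S$. Then $\|v_S\|^2=\operatorname{per}A_S$. Choose a uniformly random ordered set partition $(S_1,\dots,S_\ell)$ of $[n]$ with $|S_i|=\lambda_i$, and put
$$u_\lambda=R(v_{S_1})\cdots R(v_{S_\ell})1 .$$

**Lemma 2.** *The vector $u_\lambda$ has $GL(V)$-type $\lambda$, and $\mathbb E\|u_\lambda\|^2=\bar d_\lambda(A)$.*

*Proof.* The map $x\mapsto u_\lambda$ factors through an equivariant map $\bigotimes_i\operatorname{Sym}^{\lambda_i}V\to\bigotimes_j\Lambda^{\lambda'_j}V$. The only common constituent of these modules has type $\lambda$. For orthonormal $x_i$, repeated use of (1) gives $\|u_\lambda\|=1$. Apply Lemma 1. ∎

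The next identity is essentially Li's Pieri–content expansion [7]. Let $J_i=\sum_{l<p+i}(l,p+i)$, for $1\le i\le k$, be the Jucys–Murphy elements acting on the $V$-factors of $u\otimes v$. Put $\Theta(z)=\prod_{i=1}^k(z+J_i)$.

**Lemma 3.** *If $u$ has degree $p$, then $z^{\overline k}F_{u,v}(z)=\langle u\otimes v,\Theta(z)(u\otimes v)\rangle$.*

*Proof.* Call $1,\dots,p$ old labels. The product $\Theta(z)$ is the sum of all permutations in which no cycle contains two old labels, with weight $z$ for each cycle containing no old label.

Consider the terms whose moved old labels form a given $j$-set $I$. They lie in the double coset $S_k\tau_IS_k$, so they have the same expectation in $u\otimes v$ as $\tau_I$. There are $k^{\underline j}$ choices for the images of $I$. Inserting the other new labels one at a time gives total weight $(z+j)\cdots(z+k-1)$. Now use (2). ∎

## 3. Removing a row: proof of Theorem B

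Call a pair $(k,r)$ of positive integers *good* if
$$\|R(v)u\|^2\le F_{u,v}(r)$$
for all $u\in\mathcal F$, all $k$-dimensional subspaces $W\subseteq V$, and all symmetric $v\in W^{\otimes k}$. Every $v_S$ with $|S|=k$ has this form. Since $B_j\ge0$, goodness is preserved when $r$ decreases.

**Proposition 4.** *Suppose $\lambda$ has $r+1$ rows, one of which has length $k$, and $(k,r)$ is good. Then $\bar d_\lambda$ is at most a convex combination of the $\bar d_\nu$ with $\ell(\nu)\le r$ and $\nu_1\ge\lambda_1$.*

*Proof.* Let $\beta$ be $\lambda$ with that row deleted. Then $u_\lambda=\pm R(v_S)u_\beta$, so $\bar d_\lambda(A)\le\mathbb EF_{u_\beta,v_S}(r)$.

By Pieri's rule, the types $\nu$ occurring in $u_\beta\otimes v_S$ arise from $\beta$ by adding a horizontal $k$-strip. In particular $\nu_1\ge\lambda_1$ and $\ell(\nu)\le r+1$. On type $\nu$, the operator $\Theta(r)$ acts by $\prod_{\square\in\nu/\beta}(r+\operatorname{ct}\square)$. This is nonnegative, and it vanishes if $\ell(\nu)=r+1$. Finally, $F_{u_\beta,v_S}=1$ for orthonormal vectors. Lemmas 1 and 3 finish the proof. ∎

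To prove goodness, we may discard from $F_{u,v}(r)$ the nonnegative terms with $C\not\subseteq[k]$. The remaining terms, and (1), are expectations of degree-preserving operators on the tensor factor $\Lambda(W\otimes\mathbb C^k)$ of $\mathcal F$. So we may assume $u\in\Lambda^p(W\otimes\mathbb C^k)$. Then $\|R(v)u\|^2=F_{u,v}(-k)$, and we must show
$$F_{u,v}(-k)\le F_{u,v}(r).$$
The next proposition is where the restriction $\dim W=k$ enters. Its proof uses the fusion idea of [5].

**Proposition 5.** *For such $u$ and $v$, the function $F_{u,v}$ is a nonnegative combination of the functions*
$$F_Y(z)=\frac{\prod_{y\in Y}(z+k+y)}{z^{\overline{|Y|}}},\qquad Y=\{k-1+\operatorname{ct}\square:\square\in\kappa/\gamma\}.$$
*Here $\kappa\vdash p$ fits in a $k\times k$ square and $\kappa/\gamma$ is a horizontal strip. In particular $Y\subseteq\{0,\dots,2k-2\}$ and $|Y|\le k$.*

*Proof.* Let $z$ be real. Put
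$$X_i=\sum_{l\le p}(l,p+i)=\sum_{a,b}E_{ab}\otimes e_{ba}^{(i)},$$
where $E_{ab}\in\mathfrak{gl}(W)$ acts on $u$ and the matrix unit $e_{ba}^{(i)}$ acts on the $i$th factor of $v$. Apply the factors of $\Theta(z)$ in the order $k,k-1,\dots,1$. Since $v$ is symmetric,
$$\Theta(z)(u\otimes v)=(z+X_1)(z+1+X_2)\cdots(z+k-1+X_k)(u\otimes v).$$
The expectation of $\Theta(z)$ is real. We may therefore take the adjoint of this product, and then reverse the labels of the factors of $v$. Each factor of $v$ is acted on by only one $X_i$, so transposing in those factors gives
$$z^{\overline k}F_{u,v}(z)=\langle u\otimes\bar v,(z+k-1+X'_1)\cdots(z+X'_k)(u\otimes\bar v)\rangle, \tag{3}$$
where $X_i'=\sum E_{ab}\otimes e^{(i)}_{ab}$.

Regard $\bar v$ as an element of $\operatorname{Sym}^kW^*$. The split Casimir operator $\sum E_{ab}\otimes E_{ba}$ between the $i$th copy of $W^*$ and everything preceding it is
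$$J_i'=-X_i'+\sum_{l<i}(p+l,p+i).$$
As above, the product in (3) acts on $u\otimes\bar v$ as $\prod_i(z+k-1-J_i')$.

The $J_i'$ are commuting self-adjoint operators. They act by scalars on the subspaces indexed by chains of highest weights in which each step lowers one coordinate by one. The Casimir eigenvalue of a highest weight $\mu$ is $\sum_a\mu_a(\mu_a+k+1-2a)$. Hence a step lowering coordinate $a$ from $t$ to $t-1$ gives $J_i'=-(k+t-a)$. On the component with initial weight $\kappa$ and final weight $\mu$, the product therefore acts by
$$\prod_{a=1}^k\ \prod_{\mu_a<t\le\kappa_a}(z+2k-1+t-a). \tag{4}$$

By the dual Cauchy formula, $\kappa$ fits in a $k\times k$ square. By Pieri's rule, only weights with $\kappa_1\ge\mu_1\ge\kappa_2\ge\dots\ge\kappa_k\ge\mu_k$ occur. So the cells with $t\ge1$ in (4) form a horizontal strip, say of size $j$, and have distinct contents. The other cells have $a=k$ and $t=0,-1,\dots,j-k+1$. They contribute $(z+j)\cdots(z+k-1)$. Thus (4) equals $z^{\overline k}F_Y(z)$. The coefficients in the combination are the squared norms of the components of $u\otimes\bar v$. ∎

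**Proposition 6.**

* (a) *If $k\le2$, then $\|R(v)u\|\le\|v\|\|u\|$. In particular $(k,r)$ is good for all $r$.*
* (b) *The pairs $(3,14)$ and $(5,9)$, all pairs $(k,5)$, and all pairs with $k\ge5r$ are good.*
* (c) *The pairs $(4,9)$ and $(6,6)$ are good.*

*Proof.* Write $j=|Y|$. Then $F_Y(-k)=(-1)^j\prod_{y\in Y}y/k^{\underline j}$, which is nonpositive for odd $j$.

**(a)** For $k\le2$ we always have $F_Y(-k)\le1$. The coefficients in Proposition 5 sum to $\|u\|^2\|v\|^2=B_0$.

**(b)** Assume $k\ge2$. Since $y/(r+k+y)$ increases with $y$,
$$\frac{F_Y(-k)}{F_Y(r)}\le\Pi_j:=\prod_{i=0}^{j-1}\frac{(2k-2-i)(r+i)}{(k-i)(r+3k-2-i)} .$$
The factors increase with $i$. So $\Pi_j\le1$ implies $\Pi_i\le1$ for all $i\le j$.

For $(3,14)$ we have $\Pi_2=1$, and for $(5,9)$ we have $\Pi_4=18/19$. For the other pairs we show that
$$T(k,r):=\Pi_k=\binom{2k-2}{k}\prod_{i=0}^{k-1}\frac{r+i}{r+2k-1+i}\le1 .$$
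The values of $T(k,5)$ for $k=2,\dots,6$ are $\frac5{12},\frac7{11},\frac{10}{13},\frac{14}{17},\frac{525}{646}$. For $k\ge6$,
$$\frac{T(k+1,5)}{T(k,5)}=\frac{2k(2k-1)}{k^2-1}\cdot\frac{k+5}{3k+4}\cdot\frac{2k+4}{3k+5}\cdot\frac{2k+5}{3k+6}\le4\cdot\frac{17}{69}<1,$$
because the last three fractions decrease with $k$. If $k\ge5r$, then
$$T(k,r)\le4^{k-1}\cdot2\prod_{i=0}^{k-1}\frac{r+i}{r+2k+i}\le4^k\exp\Big(k\int_0^1\log\frac{0.2+t}{2.2+t}\,dt\Big)<1,$$
since the integral is $-1.446\ldots<-\log4$.

**(c)** We first prove an extra inequality for small degree $p$:
$$B_k\le f_pB_1,\qquad\text{where } f_p=1\text{ for }p\le k+1,\quad f_{k+2}=2. \tag{5}$$
Take a Schmidt decomposition $v=\sum_as_ae_a\otimes v_a$. It has at most $k$ terms, and the $v_a$ are symmetric unit tensors. For each colour $c\le k$,
$$R(v)^*=\pm\sum_as_aR'(v_a)^*\psi_c(e_a),$$
where $R'$ uses the other $k-1$ colours. By (1) and (2), the squared norm of $R'(v_a)$ is at most $1$ in degrees $0$ and $1$, and at most $2$ in degree $2$. By Cauchy–Schwarz,
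$$B_k=\|R(v)^*u\|^2\le f_pk\sum_as_a^2\|\psi_c(e_a)u\|^2=f_pk\,b_{\{c\}}.$$
Averaging over $c$ proves (5).

Expand $F_Y(z)=\sum_iB_i(Y)\,k^{\underline i}/z^{\overline i}$. Each $B_i$ is the combination of the $B_i(Y)$ with the coefficients of Proposition 5. Comparing expansions at $z=\infty$, and residues at $z=1-k$, gives
$$kB_1(Y)=\sum_{y\in Y}(k+y)-\binom j2\ge0,\qquad B_k(Y)=\begin{cases}\prod_{y\in Y}(y+1)/k!,&j=k,\\0,&j<k.\end{cases}$$
Put $\Gamma(Y)=F_Y(r)-F_Y(-k)$. By (5) it suffices to prove
$$\Gamma(Y)\ge\tfrac27\big(B_1(Y)-B_k(Y)/f_p\big)\quad(p\le k+2),\qquad\Gamma(Y)\ge0\quad(p\ge k+3). \tag{6}$$

*Case $j<k$.* We show $\Gamma(Y)\ge\frac27B_1(Y)$. This is trivial for $j=0$. Listing $Y$ as $y_0<y_1<\cdots$, we have
$$F_Y(r)=\prod_{i<j}\Big(1+\frac{k+y_i-i}{r+i}\Big)\ge\frac{k}{r+k-2}B_1(Y).$$
The coefficient is $\frac4{11}$ for $(4,9)$ and $\frac35$ for $(6,6)$. This settles odd $j$.

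For $(6,6)$ and $j=2,4$ we have $\Pi_4<\Pi_2=\frac3{11}$. Hence $\Gamma(Y)\ge\frac8{11}\cdot\frac35B_1(Y)$, which suffices.

For $(4,9)$ and $j=2$,
$$\Gamma(Y)=\frac{(13+y_0)(13+y_1)}{90}-\frac{y_0y_1}{12}.$$
This is affine in each variable, and its minimum on $[0,5]\times[0,6]$ is $\frac{13}{10}$. On the other hand $\frac27B_1(Y)\le\frac97<\frac{13}{10}$.

*Case $j=k$.* Now $\kappa_1=k$, and the strip consists of the bottom cell of every column. So $Y=\{k-1+t-\kappa'_t:1\le t\le k\}$. Direct substitution gives the following values.

| $\kappa$ | $F_Y(-k)$ | $F_Y(r)$ | $B_1(Y)$ | $B_k(Y)$ |
|---|---|---|---|---|
| $(4)$ | $15$ | $>7.8$ | $7$ | $35$ |
| $(4,1)$ | $10$ | $>7.3$ | $27/4$ | $105/4$ |
| $(4,2)$ | $15/2$ | $>6.9$ | $13/2$ | $21$ |
| $(4,1,1)$ | $5$ | $>6.8$ | $13/2$ | $35/2$ |
| $(4,3)$ | $6$ | $>6.5$ | $25/4$ | $35/2$ |
| $(6)$ | $210$ | $161.5$ | $11$ | $462$ |
| $(6,1)$ | $168$ | $152$ | $65/6$ | $385$ |
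| $(6,2)$ | $140$ | $>143$ | $32/3$ | $330$ |
| $(6,1,1)$ | $126$ | $142.5$ | $32/3$ | $308$ |

The table verifies (6) for $p\le k+2$. If $p\ge k+3$, then $\kappa$ contains $(4,3)$ or $(4,1,1)$ when $k=4$, and it contains $(6,2)$ or $(6,1,1)$ when $k=6$. For these four shapes $F_Y(-k)/F_Y(r)<1$, and this ratio does not increase as $\kappa$ grows. This proves (6). ∎

**Proof of Theorem B.** For case 1, fix $n\le43$ and induct on $\ell=\ell(\lambda)$. The case $\ell=1$ is the permanent. Let $k$ be the smallest part. If $k\le2$ or $\ell\le6$, then $(k,\ell-1)$ is good. Otherwise $k\ell\le43$ forces $k=3,4,5,6$, with $\ell-1\le13,9,7,6$ respectively. These pairs are also good, so Proposition 4 applies.

For cases 2 and 3, suppose $\lambda$ arises from a dominated partition $\beta$ by adjoining a part $k\le2$. Proposition 6(a) and (L) give
$$\bar d_\lambda(A)\le\mathbb E\big[\bar d_\beta(A_{S^c})\operatorname{per}A_S\big]\le\operatorname{per}A.$$
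So we may delete all parts equal to $1$ or $2$. It remains to treat partitions with $\ell\le6$ or $\lambda_1\ge5(\ell-1)$. Apply Proposition 4 with $k=\lambda_1$. Each of these two conditions passes to the resulting partitions $\nu$, so induction on $\ell$ finishes the proof. ∎

## 4. A lower bound for the permanent

**Proposition 7.** *For every correlation matrix $A$ there are weights $w_i\in(0,1]$ such that the matrix $\Delta=\big(\sqrt{w_iw_j}\,(a_{ij}-\delta_{ij})\big)$ satisfies*
$$\|\Delta\|\le4\cdot10^4,\qquad\log\operatorname{per}A\ge\sum_i\log\frac1{w_i}+10^{-6}\|\Delta\|_F^2 .$$

The use of a convex program with Gaussian rounding follows Anari, Gurvits, Oveis Gharan and Saberi [1]. A different weighted lower bound appears in Zhang's proof of Chollet's conjecture [12]. That bound is of fourth order in $A-I$ near the identity, whereas we need second order.

For PSD $H$ put $Q(H)=\operatorname{per}\frac{I+H}2$. This is the average of $\operatorname{per}H_S$ over all subsets $S$. By (L), a correlation matrix satisfies $1\le Q(A_S)\le Q(A)\le\operatorname{per}A$.

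**Lemma 8.** *For PSD $H$ and any vector $c$, the coefficient of $t^j$ in $Q(H+tcc^*)$ is at least*
$$\frac{j!}{4^j}\sum_{|S|=j}\frac{Q(H_{S^c})^2}{Q(H)}\prod_{i\in S}|c_i|^2 .$$

*Proof.* Let $z$ be a complex Gaussian vector with covariance $H$, and let $g$ be an independent complex Gaussian of variance $t$. Put $Z_i=(1+|z_i|^2)/2$. By Wick's formula, $Q(H+tcc^*)$ is the expectation of the product over $i$ of
$$\frac{1+|z_i+gc_i|^2}2=Z_i\Big|1+\frac{gc_i\bar z_i}{2Z_i}\Big|^2+\frac{|gc_i|^2}{4Z_i}.$$
Expand the product, and let $S$ be the set of indices at which the second summand is chosen. The dependence of this term on $g$ is $|g^{|S|}q(g)|^2$, for a polynomial $q$ with $q(0)=1$. Its expectation over $g$ is coefficientwise at least $|S|!\,t^{|S|}$. Finally, Cauchy–Schwarz gives
$$\mathbb E\,\frac{\prod_{i\notin S}Z_i}{\prod_{i\in S}Z_i}\ge\frac{\big(\mathbb E\prod_{i\notin S}Z_i\big)^2}{\mathbb E\prod_iZ_i}=\frac{Q(H_{S^c})^2}{Q(H)}.\qquad∎$$

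**Lemma 9.** *Let $A$ be the Gram matrix of $n$ unit vectors $x_i$, and put $P=\operatorname{per}A$. Let $\Sigma$ be a PSD operator on $V$ and put $y_i=\langle x_i,\Sigma x_i\rangle$.*

* (a) *If $r_i:=\sum_{j\ne i}|a_{ij}|^2\le K$ for all $i$, then $\log P\ge\|A-I\|_F^2/(64+6K)$.*
* (b) *If $y_i\le1$ for all $i$, then $\sum_iy_i\le6\operatorname{tr}\Sigma+960+36\log P$.*
* (c) *In all cases, $\log P\ge\sum_i\log y_i-n-\operatorname{tr}\Sigma$.*

*Proof.* **(a)** We prove the bound with $Q(A)$ in place of $P$, by induction on $n$. Suppose that deleting some two indices reduces $Q$ by a factor of at least $2$. This deletion reduces $\|A-I\|_F^2$ by at most $4K$. Since $4K/(64+6K)<\log2$, induction applies.

Otherwise fix $i$, put $T=[n]\setminus\{i\}$, and let $c=(a_{ji})_{j\in T}$. Expanding along row and column $i$ shows that $Q(A)-Q(A_T)$ is half the coefficient of $t$ in $Q(A_T+tcc^*)$. By Lemma 8,
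$$\frac{Q(A)}{Q(A_T)}\ge1+\frac18\sum_{j\in T}|a_{ij}|^2\frac{Q(A_{T\setminus j})^2}{Q(A_T)^2}\ge1+\frac{r_i}{32}.$$
Deleting $i$ reduces $\|A-I\|_F^2$ by $2r_i$, and $\log(1+r_i/32)\ge2r_i/(64+2K)$. So induction applies again.

**(b)** For a unit vector $e$ put $c_i=\langle x_i,e\rangle$. The matrix $H=A-cc^*$ is PSD, and $Q(H)\le Q(A)\le P$. By (L),
$$Q(H_{S^c})\ge\prod_i(1-|c_i|^2/2)\ge\exp(-\|c\|^2).$$
Lemma 8 at $t=1$ therefore gives, for every $s\ge0$,
$$P^2\exp(2\|c\|^2)\ge\int_0^\infty\exp(-t)\prod_i\Big(1+\frac{t|c_i|^2}4\Big)dt\ge\exp(-s)\prod_i\Big(1+\frac{s|c_i|^2}4\Big).$$
Take $s=80$ and use $1+20t\ge\exp(3t)$ on $[0,1]$. This yields $\|c\|^2\le80+2\log P$. Substituting back, every vector $\zeta=\sqrt s\,e$ satisfies
$$\sum_i\log\Big(1+\frac{|\langle x_i,\zeta\rangle|^2}4\Big)\le\|\zeta\|^2+160+6\log P .$$
Average over a complex Gaussian $\zeta$ with covariance $\Sigma$. Since $\log(1+t)\ge t-t^2/2$, the $i$th term has mean at least $y_i/4-y_i^2/16\ge y_i/6$.

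**(c)** Since $A\succeq cc^*$, we have $P\ge n!\prod_i|c_i|^2$. Hence $\prod_i|\langle x_i,\zeta\rangle|^2\le P\exp\|\zeta\|^2$ for all $\zeta$. Take logarithms and average over the same Gaussian. The logarithm of a standard exponential variable has mean greater than $-1$. ∎

**Proof of Proposition 7.** Let $K=2\cdot10^4$. Choose $\Sigma\succeq0$ maximizing $\sum_i\log(1+y_i)-K\operatorname{tr}\Sigma$. The first-order conditions are
$$\sum_i\frac{x_ix_i^*}{1+y_i}\preceq KI,\qquad K\operatorname{tr}\Sigma=\sum_i\frac{y_i}{1+y_i}.$$
Put $w_i=1/\max(1,y_i)$. Then $\sum_iw_ix_ix_i^*\preceq2KI$. Consequently $\|\Delta\|\le2K$, and $\sum_jw_j|a_{ij}|^2\le2K$ for each $i$.

Let $D=\{i:y_i>1\}$ and $T=D^c$. We claim that
$$\log\operatorname{per}A_D\ge\sum_{i\in D}\log y_i+|D|-\tfrac12\log\operatorname{per}A_T. \tag{7}$$
This is clear if $D$ is empty. Otherwise Lemma 9(b), applied to $A_T$, gives
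$$(K-6)\operatorname{tr}\Sigma\le|D|+960+36\log\operatorname{per}A_T\le961\big(|D|+\tfrac12\log\operatorname{per}A_T\big).$$
Since $961e^3<K-6$, Lemma 9(c) applied to $A_D$ and $e^3\Sigma$ gives (7).

Combining (7), (L) and Lemma 9(a), we obtain
$$\log\operatorname{per}A\ge\sum_i\log\frac1{w_i}+|D|+\frac{\|A_T-I\|_F^2}{2(64+12K)} .$$
The result follows because $\|\Delta\|_F^2\le\|A_T-I\|_F^2+4K|D|$. ∎

## 5. Small class functions

**Proof of Theorem C.** Let $A$ be a correlation matrix, and take $w$ and $\Delta$ from Proposition 7. Let $T=\operatorname{diag}(t_1,\dots,t_n)$. For a polynomial $q(t_1,\dots,t_n)$, let $\mathcal L(q)$ be the sum of the coefficients of its squarefree monomials.

Let $\mu$ be a partition with no part equal to $1$ and with $m_j$ parts equal to $j$. Put $z_\mu=\prod_jj^{m_j}m_j!$. The sum of $\prod_ia_{i,\sigma(i)}$ over the permutations whose nontrivial cycles have type $\mu$ is
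$$s_\mu=z_\mu^{-1}\,\mathcal L\Big(\prod_l\operatorname{tr}\big[(T(A-I))^{\mu_l}\big]\Big).$$
Checking on monomials shows that
$$\mathcal L(q)=\int q(2w_1e^{\mathrm i\theta_1},\dots,2w_ne^{\mathrm i\theta_n})\prod_l\Big(1+\frac{\cos\theta_l}{w_l}\Big)\frac{d\theta_l}{2\pi}.$$
Since $|1+w^{-1}\cos\theta|\le(1+\cos\theta)+(w^{-1}-1)$, this signed measure has total variation at most $\prod_lw_l^{-1}$.

On its support, $T(A-I)$ is similar to $2U\Delta$ with $U$ diagonal and unitary. So for $j\ge2$,
$$\big|\operatorname{tr}[(T(A-I))^j]\big|\le2^j\|\Delta\|^{j-2}\|\Delta\|_F^2.$$
Put $\delta=10^{-5}$, so that $2\delta\|\Delta\|\le0.8$. Then
$$\sum_\mu\delta^{|\mu|}|s_\mu|\le\prod_lw_l^{-1}\exp\Big(\|\Delta\|_F^2\sum_{j\ge2}\frac{(2\delta)^j\|\Delta\|^{j-2}}j\Big)\le\prod_lw_l^{-1}\exp\big(10\delta^2\|\Delta\|_F^2\big).$$
By Proposition 7, this is at most $\operatorname{per}A$. ∎

**Corollary 10.** *There are $\varepsilon>0$ and $n_1$ such that every $\lambda\vdash n$ with $n\ge n_1$ and $\ell(\lambda)\le\varepsilon n$ is dominated.*

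*Proof.* Put $\delta=10^{-5}$, $\eta=\delta^2/a_0$ and $\varepsilon=\eta\delta^3/18$. If $\lambda_1\ge5\varepsilon n$, Theorem B applies. Assume $\lambda_1<5\varepsilon n$. We check that $\chi^\lambda/f^\lambda$ satisfies the hypothesis of Theorem C.

Let $s=s(\sigma)$, so that $s/2\le|\sigma|\le s$. If $s\le\eta n$, then (FS) gives the bound $\delta^{2|\sigma|}\le\delta^s$.

If $s>\eta n$, restrict to the symmetric group on the moved points. Then $\chi^\lambda(\sigma)/f^\lambda$ is a convex combination of values $\chi^\nu(\sigma')/f^\nu$, where $\nu\subseteq\lambda$, $|\nu|=s$, and $\sigma'$ is fixed-point-free. Every hook of $\nu$ has length at most $6\varepsilon n$. Hence
$$f^\nu\ge\frac{s!}{(6\varepsilon n)^s}\ge\Big(\frac{\eta}{6e\varepsilon}\Big)^s\ge\delta^{-3s}.$$
For large $n$, (LS) gives $|\chi^\nu(\sigma')|/f^\nu\le(f^\nu)^{-1/3}\le\delta^s$. ∎

## 6. Many short rows: proof of Theorem A

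A large partition not covered by Corollary 10 has many equal short rows. We remove these in blocks.

**Lemma 11.** *For each $k$ there are $L=L_k$ and $C_k$ with the following property. If $\lambda$ arises from $\beta$ by adjoining $L$ parts equal to $k$, then every correlation matrix $A$ satisfies*
$$\bar d_\lambda(A)\le\mathbb E\big[\bar d_\beta(A_{S^c})\,(1+C_k\|A_S-I\|_F^2)\big],$$
*where $S$ is a uniformly random set of size $kL$.*

*Proof.* Choose $L$ so that $q=kL$ satisfies
$$(1-1/k)^q\binom{q+k^2}{k^2}<1. \tag{8}$$
Fix $S$ and relabel it as $[q]$. Let $M=R(v_{S_1})\cdots R(v_{S_L})$ and $G=\mathbb E\,M^*M$, the average being over partitions of $S$ into $k$-sets. By Lemma 2 it suffices to prove
$$\|G\|\le1+C_k\|A_S-I\|_F^2. \tag{9}$$
The norm of $G$ depends only on $A_S$. We may compute it on $\Lambda(\mathbb C^q\otimes\mathbb C^k)$, taking the $x_i$ to be the columns of $A_S^{1/2}$.

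For $\xi\in(\mathbb C^k)^{\otimes q}$ put
$$M(\xi)=\sum_c\xi_c\,\psi^*_{c_1}(x_1)\cdots\psi^*_{c_q}(x_q).$$
Reordering creation operators gives $M=\pm M(\xi)$, where $\xi$ is the product of the unit determinant tensors on $S_1,\dots,S_L$. The $SL_k$-invariant tensors form an irreducible $S_q$-module of shape $(L^k)$. Hence $\varrho=\mathbb E\,\xi\xi^*$ is the projection onto them, divided by $f^{(L^k)}$.

Let $\varrho_s$ be the partial trace of $\varrho$ onto $s$ factors. An invariant tensor pairs each $SL_k$-type on those factors with the dual type on the other $q-s$ factors. The latter is the $GL_k$-module $V_\nu$ for some $\nu\subseteq(L^k)$ with $|\nu|=q-s$. By Schur–Weyl duality and the hook-content formula, the corresponding eigenvalue of $\varrho_s$ is
$$\frac{f^\nu}{f^{(L^k)}\dim V_\nu}=\frac1{q^{\underline s}}\prod_{\square\in(L^k)/\nu}(k+\operatorname{ct}\square).$$
Number these $s$ cells $t=0,\dots,s-1$ in order of nonincreasing column. Cell $t$ lies in a column at most $L-\lfloor t/k\rfloor$. So its factor is at most $(q-t+k^2)/k$, and
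$$\|\varrho_s\|\le k^{-s}\prod_{t<s}\Big(1+\frac{k^2}{q-t}\Big).$$

Suppose first that $A_S=I$. Then
$$G=\sum_{c,c'}\varrho_{c,c'}\prod_{i=1}^q\psi_{c'_ii}\psi^*_{c_ii}.$$
This operator preserves each occupation number $n_i=\sum_c\psi^*_{ci}\psi_{ci}$. Consider a joint eigenspace on which exactly $s\ge1$ of the $n_i$ are nonzero. A factor with $n_i=0$ acts as $\delta_{c_ic'_i}$, so $\varrho$ is replaced by $\varrho_s$. The linear map $\xi\xi^*\mapsto M(\xi)^*M(\xi)$ on the remaining $s$ indices is positive. It sends the identity to $\prod_{n_i\ne0}(k-n_i)\le(k-1)^s$. On this eigenspace, therefore,
$$G\le\prod_{t<s}\Big(1-\frac1k\Big)\Big(1+\frac{k^2}{q-t}\Big)<1 .$$
The last inequality holds because the factors are nondecreasing in $t$ and their product for $s=q$ is the left side of (8).

For general $A_S$, the operator $G$ preserves degree and depends continuously on $A_S$. So for $A_S$ near $I$, its norm in positive degrees is less than $1$. In degree zero it is the scalar $\bar d_{(k^L)}(A_S)$. Every nonidentity permutation uses at least two off-diagonal entries, so
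$$\bar d_\tau(H)\le1+q!\,\|H-I\|_F^2 \tag{10}$$
for every $q$, every $\tau\vdash q$ and every correlation matrix $H$ of order $q$. This proves (9) near $I$. Compactness of the set of correlation matrices gives (9) everywhere. ∎

**Lemma 12.** *Given $b$ and $C>0$, there is an $N_0$ with the following property. Let $A$ be a correlation matrix of order $N\ge N_0$. Let $(S_i)$ be a uniformly random partition of $[N]$ into blocks of prescribed sizes at most $b$. Then*
$$\mathbb E\prod_i\big(1+C\|A_{S_i}-I\|_F^2\big)\le\operatorname{per}A.$$

*Proof.* The product expands into terms indexed by sets of disjoint pairs, with weight $2C|a_{ij}|^2$ for each pair. The probability that $t$ given disjoint pairs each lie within a block is at most $(Nb)^t/N^{\underline{2t}}\le(e^2b/N)^t$. Thus the left side is at most
$$\exp\big(Ce^2b\,\|A-I\|_F^2/N\big).$$

Put $P=\operatorname{per}A$. In Proposition 7, at most $4\log P/\log N$ of the weights are less than $N^{-1/4}$. Each such index contributes at most $2N$ to $\|A-I\|_F^2$. The remaining entries contribute at most $\sqrt N\,\|\Delta\|_F^2$. Therefore
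$$\frac{\|A-I\|_F^2}N\le\Big(\frac8{\log N}+\frac{10^6}{\sqrt N}\Big)\log P .$$
The coefficient tends to zero as $N\to\infty$, which proves the lemma. ∎

**Proof of Theorem A.** Take $\varepsilon$ and $n_1$ from Corollary 10. Put $K=\lceil2/\varepsilon\rceil$ and $E=\sum_{k\le K}L_k$. Choose an integer $b$ exceeding $n_1$, $2E/\varepsilon$ and all $kL_k$ with $k\le K$. Choose $C$ exceeding $b!$ and all $C_k$ with $k\le K$. Let $N_0$ be given by Lemma 12. All these constants are absolute.

Let $\lambda\vdash n$ with $n$ large. For each $k\le K$, delete groups of $L_k$ parts equal to $k$ for as long as possible. Let $\beta$ be the remaining partition and put $N=n-|\beta|$. Then
$$\ell(\beta)\le E+\varepsilon|\beta|/2. \tag{11}$$
Iterating Lemma 11 gives
$$\bar d_\lambda(A)\le\mathbb E\Big[\bar d_\beta(A_{S_0})\prod_{i\ge1}\big(1+C\|A_{S_i}-I\|_F^2\big)\Big]. \tag{12}$$
Here $(S_0,S_1,\dots)$ is a uniformly random partition of $[n]$ with $|S_0|=|\beta|$ and with prescribed sizes $|S_i|\le b$ for $i\ge1$. There are three cases.

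* **$N<N_0$.** By (11), $\ell(\lambda)\le N_0+E+\varepsilon n/2$, which is at most $\varepsilon n$ for large $n$. Corollary 10 applies to $\lambda$.
* **$N\ge N_0$ and $|\beta|\le b$.** Bound the first factor in (12) by (10). Then apply Lemma 12 to $A$, treating $S_0$ as one more block.
* **$N\ge N_0$ and $|\beta|>b$.** By (11) and Corollary 10, $\beta$ is dominated. Condition on $S_0$ and apply Lemma 12 to its complement. Together with (L), this gives
$$\bar d_\lambda(A)\le\mathbb E\big[\operatorname{per}A_{S_0}\operatorname{per}A_{S_0^c}\big]\le\operatorname{per}A .$$

In each case $\lambda$ is dominated. ∎
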